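# One slice of the escaping set determines a complex Hénon map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ and $g$ be polynomial automorphisms of $\mathbb C^2$ of positive entropy. Suppose that two holomorphic discs, however small, cut out the same nontrivial slice of the non-escaping sets $K_f^+$ and $K_g^+$. We prove that a polynomial automorphism then carries one disc to the other and conjugates an iterate of $f$ to an iterate of $g$. In particular, every local holomorphic symmetry of the escaping set at a boundary point is polynomial, and the forward Julia set is nowhere saturated by a local holomorphic foliation. We also solve the $C^1$ conjugacy problem of Friedland and Milnor for every map having a non-real saddle multiplier.

## 1. Introduction

A polynomial automorphism $f$ of $\mathbb C^2$ is *loxodromic* if it has positive entropy. Let $K_f^+$ be the set of points with bounded forward orbit, $U_f^+$ its complement (the escaping set), $J_f^+=\partial K_f^+$, and $G_f$ the forward Green function.

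### Known results

* Lamy [La] proved that $K_f^+=K_g^+$ forces $f$ and $g$ to share an iterate. Vigny [Vi] extended this to Hénon–Sibony maps in higher dimension.
* Cantat and Dujardin [CD1] proved that a biholomorphism of $\mathbb C^2$ conjugating $f$ to $g$ is polynomial. Bera and Verma [BV] reached this conclusion assuming only that it maps $K_f^+$ onto $K_g^+$. For maps of equal degree, they also treated biholomorphisms between the "Short $\mathbb C^2$" domains $\{G_f<a\}$ and $\{G_g<b\}$.
* Question 31 of the problem list [X] asks whether $J^+$ can be locally saturated by a holomorphic foliation. Cantat and Dujardin [CD2] excluded foliations of all of $\mathbb C^2$. When the Julia set is disconnected, they also excluded foliations of a neighbourhood of the closure of the saddle points.
* Friedland and Milnor [FM] studied whether $C^1$-conjugate maps are polynomially conjugate up to complex conjugation, and proved this in degree 2. It is proved in [CD2] for real-analytic conjugacies, provided that some saddle has two non-real multipliers. By [CD3], $C^1$ conjugacy classes are finite among Hénon maps of given degree, and among compositions of given multidegree and multi-Jacobian.

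These rigidity theorems for $K^+$ use the whole of $K^+$. In one variable, local isomorphisms of Julia sets are known to be algebraic under additional hypotheses on the maps or on their equilibrium measures [DFG, JX].

### New results

Throughout, $f$ and $g$ are arbitrary loxodromic automorphisms. Nothing is assumed about their degrees, Jacobians or hyperbolicity.

**Theorem A.** *Let $\gamma_1,\gamma_2:\mathbb D\to\mathbb C^2$ be holomorphic maps such that*
$$\gamma_1^{-1}(K_f^+)=\gamma_2^{-1}(K_g^+),$$
*and assume that this set is neither $\emptyset$ nor $\mathbb D$. Then there are a polynomial automorphism $P$ and integers $m,n\ge1$ such that*
$$\gamma_2=P\circ\gamma_1\qquad\text{and}\qquad Pf^mP^{-1}=g^n.$$

Conversely, any such $P$ maps $K_f^+$ onto $K_g^+$. So Theorem A is a complete conformal classification of slices. The conjugacy needs an even weaker hypothesis.

**Theorem B.** *Let $\gamma_1,\gamma_2:\mathbb D\to\mathbb C^2$ be holomorphic. If the measures $\Delta(G_f\circ\gamma_1)$ and $\Delta(G_g\circ\gamma_2)$ are not mutually singular, then some positive iterates of $f$ and $g$ are polynomially conjugate.*

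**Corollary C.** *Let $V$ be a connected open set meeting $J_f^+$. Let $\sigma:V\to\mathbb C^2$ be holomorphic, with $\sigma^{-1}(U_g^+)=U_f^+\cap V$. Then $\sigma$ is the restriction of a polynomial automorphism that conjugates an iterate of $f$ to an iterate of $g$.*

**Corollary D.** *No open set $V$ meeting $J_f^+$ carries a holomorphic foliation by curves for which $J_f^+\cap V$ is saturated.*

**Corollary E.** *For $0<a,b<\infty$, every biholomorphism $\{G_f<a\}\to\{G_g<b\}$ is the restriction of a polynomial automorphism that conjugates iterates of $f$ and $g$.*

**Corollary F.** *Suppose that a $C^1$ diffeomorphism of $\mathbb C^2$ conjugates $f$ to $g$, and that some saddle periodic point of $f$ has a non-real multiplier. Then $f$ is polynomially conjugate to $g$ or to its complex conjugate $\bar g$.*

Corollary D answers the question from [X]. Corollary F leaves open the case in which all saddle multipliers are real.

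### Method

Blowing up the two discs gives two entire curves along which $G_f$ and $G_g$ are proportional. Together they satisfy a transcendental differential equation near one point at infinity. In §5 we turn it into an algebraic equation. The tools are an auxiliary polynomial, as in Siegel's method, and the Ahlfors–Schwarz lemma for symmetric differentials, as in [GG].

A non-extension theorem for $\partial G_f$ (§4) then shows that the resulting variety is the graph of an automorphism. Its proof includes a two-phase blow-up in the spirit of [KPT]. In §7 we show that two distinct nearby discs with the same slice would contradict the same non-extension theorem.

## 2. Background

Theorems A and B are unchanged if we conjugate $f$ and $g$ separately or replace them by iterates. By [FM] and [BLS] we may therefore assume that
$$f=h_\ell\circ\dots\circ h_1,\qquad h_k(x,y)=(y,\;q_k(y)-a_kx),$$
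and that $f$ has a saddle fixed point $p$. Here $a_k\neq0$, and $q_k$ is monic of degree $d_k\ge2$ with no term of degree $d_k-1$. Put $d=d_1\cdots d_\ell$. We normalize $g$ in the same way. Symbols without a subscript refer to $f$.

Extend $q_k,a_k,d_k$ periodically to $k\in\mathbb Z$. Define polynomials $y_k$ and numbers $D_k$ by
$$y_0=x,\quad y_1=y,\quad y_{k+1}=q_k(y_k)-a_ky_{k-1};\qquad D_1=1,\quad D_{k+1}=d_kD_k. \tag{1}$$
Thus $f^n=(y_{n\ell},y_{n\ell+1})$. The first three facts below are standard [BS1, HO].

**(F1)** The forward and backward Green functions $G$ and $G^-$ are continuous, nonnegative and plurisubharmonic, with zero sets $K^+$ and $K^-$. They satisfy
$$G\circ f=d\cdot G,\qquad G^-\circ f=G^-/d,\qquad \max(G,G^-)=\log^+\|\cdot\|+O(1).$$
The set $U^+$ is connected, and $G$ is pluriharmonic on it. We put $\omega=2\partial G$. This is a holomorphic 1-form on $U^+$ without zeros, and its real part is the differential of $G$.

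**(F2)** For large $R$, the sets $V_k=\{|y_k|>\max(|y_{k-1}|,R)\}$ increase with $k$ and exhaust $U^+$. On $V_k$ the Böttcher function $\varphi_k=y_k\prod_{j\ge k}(y_{j+1}/y_j^{d_j})^{D_k/D_{j+1}}$ satisfies
$$\log|\varphi_k|=D_kG,\qquad |\varphi_k-y_k|\le C\,\frac{1+|y_{k-1}|}{|y_k|}.$$
For fixed $k$, the points of $K^-$ at which $G$ is large lie in $V_k$. We have $|x|^2\le C(1+|y|)$ on $K^-$, and $|y|^2\le C(1+|x|)$ on $K^+$. On each compact set, $|y_k|\le Ce^{D_kG}$ for all $k\ge0$.

**(F3)** If $B$ is an algebraic curve and $n$ is large, then $x/y\to0$ at infinity on $f^n(B)$.

Hence $G$, and likewise $G^-$, tends to infinity at infinity on every algebraic curve. It also follows that $f$ has no invariant algebraic curve, and that nonconstant entire curves in $K^\pm$ are Zariski dense.

Let $\gamma:X\to\mathbb C^2$ be holomorphic, where $X$ is a connected Riemann surface. Its *slice* is $\gamma^{-1}(K^+)$. We call $\gamma$ a *transversal* if its slice is neither $\emptyset$ nor $X$. Put
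$$u_\gamma=G\circ\gamma,\qquad \mu_\gamma=\tfrac1{2\pi}\Delta u_\gamma,\qquad S_\gamma=\operatorname{supp}\mu_\gamma=\partial\{u_\gamma>0\}.$$
For a transversal, $S_\gamma$ is nonempty and has no isolated points. By (F3) and the minimum principle, the normalization of any irreducible algebraic curve is a transversal.

Let $\psi:\mathbb C\to W^u(p)$ parametrize the unstable manifold, with $f\psi(\zeta)=\psi(\lambda\zeta)$. Put
$$u=G\circ\psi,\qquad A=\{u>0\},$$
so that $u(\lambda\zeta)=d\cdot u(\zeta)$. A *crossing* of $\gamma$ is a parameter at which $\gamma$ is immersed and meets $W^s(p)$ transversally.

**(F4)** The crossings of a transversal form a dense subset of $S_\gamma$ ([BLS]; [DL, Lemma 5.1]). At a crossing $t$ there is $\alpha=\alpha(\gamma,t)\ne0$ such that
$$f^n\gamma(t+\lambda^{-n}\zeta)\longrightarrow\psi(\alpha\zeta) \tag{2}$$
locally uniformly on $\mathbb C$. If $\gamma_j\to\gamma$, then for large $j$ the crossing has a *continuation* $t_j\to t$, with $\gamma_j(t_j)$ in the same small piece of $W^s(p)$. Moreover $\alpha(\gamma_j,t_j)\to\alpha$, and
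$$f^{n_j}\gamma_j(t_j+\lambda^{-n_j}\zeta)\to\psi(\alpha\zeta)\quad\text{whenever } n_j\to\infty.$$

These limits follow from [DF, Lemma 4.2]: in suitable coordinates at $p$, one has $f^n(\lambda^{-n}X,Y)\to(X,0)$ uniformly near the origin.

**(F5)** If some component of $A$ is simply connected, then $|\operatorname{Jac}f|\le1$ [BS6, Theorem 0.1 and Corollary 7.4].

**(F6)** The map $f$ preserves no algebraic foliation [Br].

**(F7)** Let $\operatorname{Sym}(f)$ be the group of polynomial automorphisms $P$ such that $G\circ P=c(P)\,G$ for some $c(P)>0$. Then $\langle f\rangle$ has finite index in $\operatorname{Sym}(f)$. Indeed, $\operatorname{Sym}(f)$ preserves the axis of $f$ in the Bass–Serre tree, and the stabilizer of this axis is virtually cyclic [La, Theorem 5.4 and Proposition 4.10].

By (F7), the numbers $c(P)$ form a discrete subgroup of $(0,\infty)$. Also, only countably many polynomial automorphisms $P$ satisfy $G_g\circ P=cG_f$ for some $c>0$. Each of them satisfies $Pf^mP^{-1}=g^n$ for some $m,n\ge1$.

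## 3. The geometry of slices

Part (a) of the next lemma is [CD2, Theorem C]. We give a short new proof.

**Lemma 3.1.** *Let $\gamma$ be a transversal.*

*(a) $S_\gamma$ does not coincide with a smooth arc near any of its points.*

*(b) If $S_\gamma$ is contained in a smooth arc near one of its points, then $d<|\lambda|$.*

*Proof.* Suppose that $S_\gamma$ is locally contained in a smooth arc, and apply (2) at a crossing on this arc. Along a subsequence the rescaled arcs converge to a line. After rescaling $\psi$, this line is $\mathbb R$. Then $u$ is harmonic off $\mathbb R$. If $S_\gamma$ locally equals the arc, then also $u=0$ on $\mathbb R$.

Since $S_\psi\subset\mathbb R$ is invariant under multiplication by $\lambda$, the number $\lambda$ is real. The Herglotz representation gives $\int_{\mathbb R}u(s)(1+s^2)^{-1}ds<\infty$. If $u\not\equiv0$ on $\mathbb R$, the relation $u(\lambda^2s)=d^2u(s)$ then forces $d<|\lambda|$. So both assertions follow once we rule out $u|_{\mathbb R}=0$.

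In that case $u=c_\pm|\operatorname{Im}\zeta|$ on the upper and lower half-planes, with $c_\pm\ge0$. If $c_+>0$, then $\varphi_k\circ\psi$ is a unimodular multiple of $e^{-iD_kc_+\zeta}$ for large $\operatorname{Im}\zeta$. The analogous statement holds in the lower half-plane. Moreover $y_k\circ\psi$ is bounded wherever $u$ is bounded. By (F2) and Liouville's theorem,
$$y_k\circ\psi=\alpha_ke^{-iD_kc_+\zeta}+\beta_ke^{iD_kc_-\zeta}+\kappa_k,\qquad \alpha_k\beta_k\ne0.$$

If $c_+$ and $c_-$ are linearly dependent over $\mathbb Q$, then $\psi(\mathbb C)$ lies in an algebraic curve, which is impossible. Otherwise the exponential $e^{i(c_--(d_1-1)c_+)\zeta}$ occurs in $q_1(y_1)\circ\psi$ but not in $(y_2+a_1y_0)\circ\psi$. This contradicts (1). ∎

**Lemma 3.2.** *The set $A$ has finitely many components, and each contains arbitrarily large discs. The group of complex affine maps preserving $A$ is discrete and contains no nontrivial translation.*

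*Proof.* The function $u$ has finite order, so the Denjoy–Carleman–Ahlfors theorem [Ha, Chapter 8] gives finiteness. Each component is therefore invariant under a power of $\lambda$, and so contains arbitrarily large discs.

The group is closed. If it is not discrete, it contains a one-parameter subgroup. Away from a possible fixed point, the orbits of this subgroup are the fibres of a submersion onto a line or a circle. Since $A$ has finitely many components, $\partial A$ is a finite union of orbits. This contradicts Lemma 3.1(a).

Finally, if the group contains the translation by $\tau$, it contains the translations by $\lambda^{-n}\tau$. Hence $\tau=0$. ∎

**Lemma 3.3.** *Let $\gamma_{1,j}$ and $\gamma_{2,j}$ converge to the same transversal $\gamma$, and suppose that they have the same slice for each $j$. Let $t$ be a crossing of $\gamma$, with continuations $t_{1,j}$ and $t_{2,j}$. Then, for large $j$,*
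$$t_{1,j}=t_{2,j}\qquad\text{and}\qquad\alpha(\gamma_{1,j},t_{1,j})=\alpha(\gamma_{2,j},t_{2,j}).$$

*Proof.* We begin with an observation. Suppose that two sequences of discs with equal slices converge to $\psi$ and $\psi\circ T$, where $T$ is affine. Let $B$ be a component of $A$. On $B$, the function $u\circ T$ is locally a limit of positive harmonic functions, so it is positive or identically zero. The same is true of $u$ on $T^{-1}(B)$. Therefore $T(B)\cap B\neq\emptyset$ implies $T(B)=B$. By Lemma 3.2, if $T$ is a translation, or is close enough to the identity, then $T=\mathrm{id}$.

Suppose that $t_{1,j}\neq t_{2,j}$ for infinitely many $j$. Put $\alpha=\alpha(\gamma,t)$. Along a subsequence, choose $n_j\to\infty$ with $\alpha\lambda^{n_j}(t_{1,j}-t_{2,j})\to\tau\ne0$. By (F4), the maps $f^{n_j}\gamma_{i,j}(t_{1,j}+\lambda^{-n_j}\zeta/\alpha)$ converge to $\psi(\zeta)$ for $i=1$ and to $\psi(\zeta+\tau)$ for $i=2$. This contradicts the observation.

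Now fix a large $j$ and apply (2) to both discs at their common crossing. The limits differ by multiplication by the ratio of the two values of $\alpha$. This ratio is close to $1$, so it equals $1$. ∎

## 4. A non-extension theorem

Call a function *admissible* if it is continuous, nonnegative, and harmonic where it is positive. Admissible functions are subharmonic.

**Lemma 4.1.** *Let $w_1,w_2$ be admissible on a disc, with Riesz measures $\mu_1,\mu_2$. Let $\phi$ be the density of the absolutely continuous part of $\mu_2$ with respect to $\mu_1$. For $\mu_1$-almost every $t$ we have $w_1(t)=0$, and $w_2(t)=0$ if $\phi(t)>0$. For $\mu_1$-almost every $t$ with $w_2(t)=0$, the following hold.*

*(a) The means $m_i(r)$ of $w_i$ on $\partial\mathbb D(t,r)$ satisfy $m_2(r)/m_1(r)\to\phi(t)$ as $r\to0$.*

*(b) There are $r_j\to0$ such that the functions $w_{i,j}(\zeta)=w_i(t+r_j\zeta)/m_1(r_j)$ are locally uniformly bounded on $\mathbb C$, and $\Delta w_{2,j}-\phi(t)\Delta w_{1,j}\to0$ as distributions.*

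*Proof.* By differentiation of measures, $\mu_1$-almost every $t$ lies in $\operatorname{supp}\mu_1$ and satisfies
$$|\mu_2-\phi(t)\mu_1|(\mathbb D(t,r))=o\big(\mu_1(\mathbb D(t,r))\big),\qquad r^2=O\big(\mu_1(\mathbb D(t,r))\big).$$
The first assertion follows, since $w_i=0$ on $\operatorname{supp}\mu_i$.

When $w_i(t)=0$, Jensen's formula reads $m_i(r)=\int_0^r\mu_i(\mathbb D(t,s))\,ds/s$. This gives (a), and also $m_1(r)/r^3\to\infty$. Choose $r_j\to0$ such that $m_1(r)/r^3\le m_1(r_j)/r_j^3$ for $r_j\le r\le r_0$. Then $m_1(Rr_j)\le R^3m_1(r_j)$ for each $R\ge1$ and all large $j$. Now (b) follows from
$$\sup_{\mathbb D(t,r)}w_i\le3m_i(2r),\qquad \mu_1(\mathbb D(t,r))\le m_1(er).\qquad∎$$

**Theorem 4.2.** *Let $\gamma:X\to\mathbb C^2$ be a transversal, $v:X\to\mathbb C^2$ a holomorphic vector field along $\gamma$, and $b$ a holomorphic function on $X$. If $\omega(v)=b$ on a nonempty open subset of $\{u_\gamma>0\}$, then $v\equiv0$.*

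*Proof.* The equality holds on a whole component $\Omega$ of $\{u_\gamma>0\}$. We work in a coordinate disc centred on $\partial\Omega$. The functions $w_1=u_\gamma\mathbf 1_\Omega$ and $w_2=u_\gamma-w_1$ are admissible, and $\mu_1\neq0$. Both functions vanish on $\operatorname{supp}\mu_1\subset\partial\Omega$. Fix a point $t$ at which Lemma 4.1 applies.

*Step 1: $\phi(t)=0$.* Suppose that $\phi(t)>0$. Choose $n_j$ with $d^{n_j}m_1(r_j)\in[1,d)$. By (F1), a subsequence of $f^{n_j}\gamma(t+r_j\zeta)$ converges to an entire curve $\beta$. Along a further subsequence, $w_{1,j}+w_{2,j}$ converges locally uniformly to a positive multiple of $u_\beta$.

Since $w_{1,j}w_{2,j}=0$, each summand inherits the modulus of continuity of the sum on discs. So we may assume that $w_{i,j}\to W_i$ locally uniformly, with $W_1W_2=0$ and $W_1\not\equiv0$. The function $W_2-\phi(t)W_1$ is harmonic, vanishes at $0$, and is not identically zero. Its zero set is exactly the slice of $\beta$. This contradicts Lemma 3.1(a).

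*Step 2: decay on a whole disc.* Write $y_k$ for $y_k\circ\gamma$, and let $\dot y_k$ be the derivative of the polynomial $y_k$ in the direction $v$. Consider the holomorphic functions
$$R_k=\dot y_k-D_k\,b\,y_k.$$
On compact subsets of $\Omega$ we have $\dot\varphi_k=D_kb\,\varphi_k$ for large $k$. By (F2), $|\varphi_k-y_k|\le Ce^{-D_kG/2}$ locally on $U^+$ for large $k$, and $|y_k|\le Ce^{D_kG}$ locally on $\mathbb C^2$.

Apply Cauchy's estimates on arbitrarily small balls of $\mathbb C^2$. They show that the subharmonic functions $D_k^{-1}\log|R_k|$ are locally uniformly bounded above, and that everywhere
$$\limsup_{k\to\infty}D_k^{-1}\log|R_k|\le w_2-\tfrac12w_1.$$
By Step 1 and Lemma 4.1(a), the right side has negative mean on some small circle centred at $t$. The mean stays negative if the centre moves slightly. The sub-mean inequality and Fatou's lemma give $\delta>0$ and a disc $X'\ni t$ such that
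$$\limsup_{k\to\infty}D_k^{-1}\log|R_k|\le-\delta\quad\text{on }X'. \tag{3}$$

*Step 3: $b\equiv0$.* Differentiating (1) gives
$$R_{k+1}-q_k'(y_k)R_k+a_kR_{k-1}=D_k\,b\,\Big[y_kq_k'(y_k)-d_kq_k(y_k)+a_k\big(d_k-\tfrac1{d_{k-1}}\big)y_{k-1}\Big].$$
Evaluate this at a point of $X'$ where $0<u_\gamma<\delta/d$. The left side tends to $0$ by (3). The bracket tends to infinity, because $y_{k-1}\to\infty$ and $y_{k-1}=o(y_k)$. Hence $b$ vanishes at this point. Such points form a nonempty open set, so $b\equiv0$.

*Step 4: $v\equiv0$.* Now $Df^nv=(R_{n\ell},R_{n\ell+1})$, which decays superexponentially on $X'$ by (3). At a point of $S_\gamma\cap X'$ the orbit is bounded, so $\|Df^nv\|\ge C^{-n}\|v\|$. Thus $v=0$ on $S_\gamma\cap X'$. This set has an accumulation point, so $v\equiv0$. ∎

In particular, $\omega$ does not extend holomorphically to a neighbourhood of any point of $J^+$.

## 5. Algebraization

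**Theorem 5.1.** *Let $\psi_2:\mathbb C\to K_g^-$ be holomorphic, with $G_g\circ\psi_2=c\,G_f\circ\psi$ for some $c>0$. Then there is a polynomial automorphism $P$ such that $\psi_2=P\circ\psi$ and $G_g\circ P=c\,G_f$.*

*Proof.* Put $\Psi=(\psi,\psi_2)$. Let $Z\subset\mathbb C^4$ be the Zariski closure of $\Psi(\mathbb C)$. Let $\widehat Z\subset\mathbb C^8$ be the Zariski closure of $\{(\Psi(\zeta),s\Psi'(\zeta)):\zeta,s\in\mathbb C\}$. Both are irreducible. By (F3), the two projections $\pi_1,\pi_2:Z\to\mathbb C^2$ are dominant. We write points of $\mathbb C^8$ as $(z,\dot z)=(z_1,z_2,\dot z_1,\dot z_2)$.

**Step 1. There is a nonempty Euclidean open set $O\subset\widehat Z$, lying over $U_f^+\times U_g^+$, on which**
$$\omega_g(z_2)(\dot z_2)=c\,\omega_f(z_1)(\dot z_1). \tag{4}$$

Use the coordinates $(\xi,\eta)=(x/y,1/y)$ on each factor. Write $w=(\xi_1,\eta_1,\xi_2,\eta_2)$, and let $\dot w$ be the induced tangent coordinates. Let $W$ be the curve $\Psi$ in these coordinates, and put $\rho=1+\|\Psi\|^2$. By (F1) and (F2), $\Psi$ is bounded wherever $u$ is bounded. There is also $\delta>0$ such that, wherever $u$ is large,
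$$\|W\|\le\rho^{-\delta},\qquad|\eta_1\eta_2|^{-1}\le\rho,\qquad\|W'\|\le C\|\Psi'\|. \tag{5}$$

Let $\widehat Z'$ be the closure of $\widehat Z$ in the coordinates $(w,\dot w)$, and let $I$ be its ideal. This variety contains the origin. By (F2), the Böttcher function $\varphi_1$ multiplied by $\eta$ extends holomorphically across $\eta=0$, with value $1$. So
$$\Theta(w,\dot w)=\eta_1\eta_2\,\big(\omega_g(z_2)(\dot z_2)-c\,\omega_f(z_1)(\dot z_1)\big)$$
is holomorphic near $0\in\mathbb C^8$. The hypothesis gives $\Theta(W,sW')=0$.

It suffices to show that $\Theta$ vanishes on some local branch of $\widehat Z'$ at $0$. Suppose that it does not. Put $n=\dim\widehat Z$, and let $\mathfrak m$ be the maximal ideal of $\mathcal O=\mathcal O_{\mathbb C^8,0}$. The local ring $\mathcal O/(I,\Theta)$ has dimension less than $n$, so
$$\dim_{\mathbb C}\mathcal O/(I,\Theta,\mathfrak m^L)=O(L^{n-1}).$$

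On the other hand, the polynomials $Q(z,\dot z)$ of degree at most $N$ restrict to a space of functions on $\widehat Z$ of dimension at least $N^n/n!$. For each such $Q$, the function $\widetilde Q=(\eta_1\eta_2)^{2N}Q$ is a polynomial in $(w,\dot w)$. Take $L=\lceil1+4/\delta\rceil N$ with $N$ large. Comparing dimensions gives a polynomial $Q$ that is not identically zero on $\widehat Z$ and satisfies $\widetilde Q\in(I,\Theta,\mathfrak m^L)$.

Choose a component $Q_m$ of $Q$, homogeneous of degree $m\le N$ in $\dot z$, that is not identically zero on $\widehat Z$. Then $h=Q_m(\Psi,\Psi')$ is an entire function that is not identically zero.

Where $u$ is large and $\|sW'\|\le\|W\|$, we have $|\widetilde Q(W,sW')|\le C\|W\|^L$. Cauchy's estimate in $s$ gives
$$|\widetilde Q_m(W,W')|\le C\|W\|^{L-m}\|W'\|^m.$$
By (5) and the choice of $L$,
$$|h|\le C\rho^{-2N}\|\Psi'\|^m. \tag{6}$$
After increasing $C$, this also holds where $u$ is bounded. So it holds on all of $\mathbb C$.

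If $m=0$, then (6) and Liouville's theorem give $h\equiv0$, since $\rho$ is unbounded. If $m\ge1$, put $\theta=\rho|h|^{2/m}$. Off the zeros of $h$, (6) gives
$$\Delta\log\theta=\Delta\log\rho\ge4\rho^{-2}\|\Psi'\|^2\ge C^{-1}\theta.$$
So $\theta|d\zeta|^2$ is a pseudometric on $\mathbb C$ whose curvature is bounded above by a negative constant. The Ahlfors–Schwarz lemma forces $\theta\equiv0$. In both cases $h\equiv0$, a contradiction.

**Step 2. $\dim Z=2$.**

Suppose that $\dim Z\ge3$, so that the general fibre of $\pi_2$ has positive dimension. Choose a general point of $O$, with $\dot z_1\neq0$. By generic smoothness, it lies on an irreducible algebraic curve in $\widehat Z$ along which $z_2$ is constant and $z_1$ is not.

On the normalization of this curve, put $\gamma=z_1$, $v=\dot z_1$ and $b=c^{-1}\omega_g(z_2)(\dot z_2)$. The function $b$ is holomorphic everywhere, because $z_2$ is constant. The image of $\gamma$ is cofinite in an algebraic curve, so $\gamma$ is a transversal. Now (4) contradicts Theorem 4.2.

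**Step 3. $\pi_2^*\omega_g=c\,\pi_1^*\omega_f$ on a nonempty open subset of $Z_{\rm reg}$.**

Let $Y\subset\mathbb C^2\times\mathbb P^1$ be the Zariski closure of the curve $(\psi,[\psi'])$. It is irreducible, dominates $\mathbb C^2$, and is invariant under the tangent map of $f$.

Suppose that $Y$ is a surface, of degree $k$ over $\mathbb C^2$. The points whose fibre does not consist of $k$ distinct points form a proper $f$-invariant algebraic set. This set is finite by (F3). Its complement is simply connected, so $k=1$. Then $Y$ defines an invariant algebraic foliation, contrary to (F6).

Hence $\dim Y=3$, and so $\dim\widehat Z\ge4$. But $\widehat Z$ lies in the closure of the tangent bundle of $Z_{\rm reg}$, which is irreducible of dimension $4$. The two varieties are therefore equal, and (4) gives the claim.

**Step 4. $G_g\circ\pi_2=c\,G_f\circ\pi_1$ on $Z$.**

We first show that $\Omega_1=\pi_1^{-1}(U_f^+)\cap Z_{\rm reg}$ is connected. Choose an algebraic curve $B$ off which $\pi_1$ is a finite unramified covering. For this argument we may compose $\pi_1$ with an iterate of $f$. So by (F3) we may assume that $x/y\to0$ at infinity on $B$.

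Take a general line $L=\{x=T+\beta y\}$ with $|\beta|<1/2$ and $|T|$ large. The closed disc $E=L\cap\{|y|\le|T|\}$ misses $B$, and $L\setminus E\subset U_f^+$ by (F2). By Bertini's theorem, the Riemann surface $\pi_1^{-1}(L\setminus B)$ is connected. It stays connected when we remove $\pi_1^{-1}(E)$, which is a finite disjoint union of closed discs.

Thus one component of $\pi_1^{-1}(U_f^+\setminus B)$ contains a whole fibre. Since $U_f^+\setminus B$ is connected, so is its preimage. This preimage is dense in $\Omega_1$, so $\Omega_1$ is connected. In the same way, $\Omega_2=\pi_2^{-1}(U_g^+)\cap Z_{\rm reg}$ is connected.

By Step 3, there is a component $\Omega$ of $\Omega_1\cap\Omega_2$ on which $G_g\pi_2=cG_f\pi_1+\kappa$ for a constant $\kappa$. Exchanging the roles of the factors if necessary, assume $\kappa\ge0$. Then $\Omega$ is closed in $\Omega_1$, so $\Omega=\Omega_1$.

Suppose that $\kappa>0$. Since $J_f^+$ is Zariski dense, $\pi_1$ is locally biholomorphic at some point lying over $J_f^+$. At that point $G_g\pi_2=\kappa>0$. So $c^{-1}\pi_2^*\omega_g$ provides a holomorphic extension of $\omega_f$ across a point of $J_f^+$, contrary to Theorem 4.2.

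Hence $\kappa=0$ and $\Omega_1=\Omega=\Omega_2$. Both functions vanish on the rest of $Z_{\rm reg}$, and the identity extends to $Z$ by continuity.

**Step 5. $Z$ is the graph of an automorphism.**

If $\pi_1$ were not proper, $Z$ would contain a branch of an algebraic curve along which $\pi_1$ is bounded and $\pi_2\to\infty$. This contradicts Step 4 and (F3). So $\pi_1$ is finite, and so is $\pi_2$. Lift both maps to the normalization $\widetilde Z$.

Suppose that $\pi_1$ ramifies along an irreducible curve $\Gamma$. The restriction of $\pi_2$ to $\Gamma$ is a transversal for $g$. Choose a general point in the boundary of its slice, which is an infinite set. In suitable local coordinates, $\Gamma=\{t=0\}$ and $\pi_1(s,t)=(s,t^k)$ with $k\ge2$.

Put $\tau(s,t)=(s,e^{2\pi i/k}t)$. Since $(\pi_1,\pi_2)$ is generically injective,
$$\pi_2\circ\tau-\pi_2=t^jv(s)+O(t^{j+1})$$
for some $j\ge1$ and some $v\not\equiv0$. By Step 4, $G_g\pi_2\tau=G_g\pi_2$. Expanding this identity in $t$ gives $\omega_g(v(s))=0$ whenever $\pi_2(s,0)\in U_g^+$. This contradicts Theorem 4.2.

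Thus $\pi_1$ is a covering over the complement of a finite subset of $\mathbb C^2$, so it has degree one. Being finite and birational onto $\mathbb C^2$, it is an isomorphism. The same holds for $\pi_2$. Take $P=\pi_2\circ\pi_1^{-1}$. ∎

## 6. Proof of Theorem B

**Proposition 6.1.** *Let $\gamma_1,\gamma_2:\mathbb D\to\mathbb C^2$ be holomorphic. Put $w_1=G_f\circ\gamma_1$ and $w_2=G_g\circ\gamma_2$, and let $\mu_1,\mu_2,\phi$ be as in Lemma 4.1. For $\mu_1$-almost every $t$ with $\phi(t)>0$, there are nonconstant affine maps $T_j\to t$, integers $k_j,l_j$, and a polynomial automorphism $P$ with $G_g\circ P=cG_f$, such that*
$$f^{k_j}\gamma_1T_j\to\psi,\qquad g^{l_j}\gamma_2T_j\to P\circ\psi$$
*locally uniformly on $\mathbb C$. If $g=f$, one can arrange that $c=\phi(t)$.*

*Proof.* Take $r_j$ from Lemma 4.1. Choose integers $k'_j,l'_j$ with $d^{k'_j}m_1(r_j)\in[1,d)$ and $d_g^{l'_j}m_1(r_j)\in[1,d_g)$. They tend to infinity. By (F1), along a subsequence,
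$$f^{k'_j}\gamma_1(t+r_j\zeta)\to\beta_1(\zeta),\qquad g^{l'_j}\gamma_2(t+r_j\zeta)\to\beta_2(\zeta),$$
where $\beta_1$ and $\beta_2$ are entire curves in $K_f^-$ and $K_g^-$. We may also assume that $\phi(t)\,d_g^{l'_j}/d^{k'_j}$ tends to some $c_1>0$.

The curve $\beta_1$ is a transversal, since $G_f\beta_1$ vanishes at $0$ and has positive mean on the unit circle. By Lemma 4.1(b), the function
$$H=G_g\beta_2-c_1G_f\beta_1$$
is harmonic. Both terms vanish on $S_{\beta_1}$, which is the common support of their Laplacians. So either $H\equiv0$, or $d<|\lambda|$ by Lemma 3.1(b).

Choose a crossing $\zeta_0$ of $\beta_1$, and put $B_n(\zeta)=\zeta_0+\lambda^{-n}\zeta/\alpha(\beta_1,\zeta_0)$. Then $f^n\beta_1B_n\to\psi$. In either case $d^nH\circ B_n\to0$, and therefore $d^nG_g\beta_2B_n\to c_1u$.

Choose $n'$ with $d_g^{n'}/d^n\in[1,d_g)$. A subsequence of $g^{n'}\beta_2B_n$ converges to an entire curve $\psi_2$ in $K_g^-$ with $G_g\psi_2=cu$ for some $c>0$. Theorem 5.1 and a diagonal argument finish the proof. If $g=f$, then $l'_j=k'_j$ and $n'=n$, so $c=\phi(t)$. ∎

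If $\mu_1$ and $\mu_2$ are not mutually singular, then $\phi>0$ on a set of positive $\mu_1$-measure. Proposition 6.1 and (F7) prove **Theorem B**. Since the numbers $c(P)$ form a discrete group, they also give the following.

**Corollary 6.2.** *There is $\varepsilon_0>0$, depending only on $f$, with the following property. If two transversals for $f$ on the same domain satisfy $(1-\varepsilon_0)\mu_{\gamma_1}\le\mu_{\gamma_2}\le(1+\varepsilon_0)\mu_{\gamma_1}$, then $\mu_{\gamma_1}=\mu_{\gamma_2}$.*

## 7. Proof of Theorem A

**Proposition 7.1.** *Let $\gamma_{1,j}$ and $\gamma_{2,j}$ be defined on discs exhausting $\mathbb C$ and converge locally uniformly to $\psi$. If they have the same slice for each $j$, then $\gamma_{1,j}=\gamma_{2,j}$ for large $j$.*

*Proof.* Fix $j$ so large that Lemma 3.3 applies at the crossing $0$ of $\psi$. Suppose that $\gamma_{1,j}\ne\gamma_{2,j}$. After a common affine change of parameter, we obtain distinct maps $\sigma_1,\sigma_2$, defined near $\overline{\mathbb D}$ and with the same slice, such that
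$$\sigma_{i,n}(\zeta):=f^n\sigma_i(\lambda^{-n}\zeta)\longrightarrow\psi(\zeta)\qquad(i=1,2).$$

**A vector field along $\psi$.** Let $\epsilon_n=\max_{\overline{\mathbb D}}\|\sigma_{2,n}-\sigma_{1,n}\|$, so that $\epsilon_n\to0$. The difference $\sigma_2-\sigma_1$ vanishes to finite order at $0$. The orbits involved stay in a fixed bounded set, on which $f^{-1}$ is Lipschitz. Hence $C^n\epsilon_n\to\infty$ for some $C$.

Keep only those $n$ for which $C^n\epsilon_n$ exceeds all earlier terms. For these, $\epsilon_{n-k}\le C^k\epsilon_n$. Since $\sigma_{i,n}(\lambda^k\zeta)=f^k\sigma_{i,n-k}(\zeta)$, the maps $(\sigma_{2,n}-\sigma_{1,n})/\epsilon_n$ are locally uniformly bounded on $\mathbb C$. Along a subsequence they converge to an entire vector field
$$v\not\equiv0.$$
We now contradict Theorem 4.2, in two cases.

**Case 1: some component of $A$ is not simply connected.**

Choose a Jordan curve in $A$ whose interior $X$ meets the slice of $\psi$. Put $u_{i,n}=G\circ\sigma_{i,n}$. For large $n$, the two functions
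$$(1+\varepsilon_0)u_{1,n}-u_{2,n},\qquad u_{2,n}-(1-\varepsilon_0)u_{1,n}$$
are positive on $\partial X$. They vanish on the common slice and are harmonic off it. By the maximum principle they are nonnegative on $X$. Hence they are admissible, and so subharmonic. Corollary 6.2 now shows that $u_{2,n}-u_{1,n}$ is harmonic on $X$.

The quotients $(u_{2,n}-u_{1,n})/\epsilon_n$ converge to $\operatorname{Re}\omega(v)$ locally uniformly on $A$, and in particular uniformly on $\partial X$. So they converge on all of $X$ to a harmonic function. Thus $\omega(v)$ agrees, on a small disc in $X\cap A$, with a function holomorphic on $X$. This contradicts Theorem 4.2.

**Case 2: all components of $A$ are simply connected.**

Here $|\operatorname{Jac}f|\le1$ by (F5). We first note that
$$v\text{ is tangent to }W^s(p)\text{ at every crossing of }\psi. \tag{7}$$
Indeed, let $\zeta_*$ be a crossing. Lemma 3.3 gives $\zeta_n\to\zeta_*$ such that $\sigma_{1,n}(\zeta_n)$ and $\sigma_{2,n}(\zeta_n)$ lie on the same smooth piece of $W^s(p)$. Dividing their difference by $\epsilon_n$ and passing to the limit gives (7).

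Let $\Omega$ be a component of $A\cap\mathbb D$. It is simply connected. Let $\chi:\mathbb D\to\Omega$ be a Riemann map, and let $\nu$ be harmonic measure seen from $\chi(0)$. The set $\partial\Omega\cap\mathbb D$ is nonempty, so it has positive $\nu$-measure, and $u$ vanishes on it. We shall show that $\omega(v)\circ\chi$ has nontangential limit $0$ at almost every boundary point corresponding to this set.

*(i) The size of $u$ near a typical point.* Makarov's theorems [Ma; Po, Chapter 8] give
$$\log|\chi'(re^{i\vartheta})|=o\Big(\log\frac1{1-r}\Big)\ \text{ for a.e. }\vartheta,\qquad \nu(\mathbb D(t,s))\le s^{1-o(1)}\ \text{ for }\nu\text{-a.e. }t.$$
By differentiation of measures, $\mu_\psi(\mathbb D(t,s))=O(\nu(\mathbb D(t,s)))$ for $\nu$-almost every $t$. Fix $t=\chi(e^{i\vartheta})\in\partial\Omega\cap\mathbb D$ with these three properties and with $v(t)\ne0$.

Let $z\to e^{i\vartheta}$ in a Stolz angle. The first property and Koebe's distortion theorem give $|\chi(z)-t|\le(1-|z|)^{1-o(1)}$. Harnack's inequality gives $u(\chi(z))\ge C^{-1}(1-|z|)$. Hence
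$$u(\chi(z))\ge|\chi(z)-t|^{1+o(1)}. \tag{8}$$

Let $M(s)$ be the maximum of $u$ on $\overline{\mathbb D}(t,s)$. By (8), $M(s)\ge s^{1+o(1)}$. The other two properties and Jensen's formula give the reverse inequality. So $M(s)=s^{1+o(1)}$.

*(ii) Subexponential growth of $v$.* For large $l$, define the integer $n_l$ and the number $N_l$ by
$$1\le d^{n_l}M(2^{-l})<d,\qquad N_l=\max_{\overline{\mathbb D}(t,2^{-l})}\|Df^{n_l}v\|.$$
The sequence $n_l$ is nondecreasing, and $n_l\sim l\log2/\log d$ by (i). We claim that
$$N_l\le e^{o(l)}. \tag{9}$$

Let $\Lambda\ge e$ bound $\|Df\|$ and $\|(Df)^{-1}\|$ on the compact set $K^-\cap\{G\le d\}$. Then
$$N_l\le\Lambda^{n_l-n_{l-1}}N_{l-1},\qquad N_l\ge\Lambda^{-n_l}\|v(t)\|.$$
Put $E_l=2n_l\log\Lambda-\log N_l$. This sequence is nondecreasing and is $O(l)$. Its increment $E_l-E_{l-1}$ is at least $n_l-n_{l-1}$, and at least $\log(N_{l-1}/N_l)$.

Fix $\varepsilon>0$. There is a constant $B$ such that, for every large $l$, the interval $[(1-\varepsilon)l,l]$ contains an index $k$ with $E_k-E_{k-1}\le B$. Call such an index *good*.

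We show that $N_k\le1$ for all large good $k$. Otherwise, take infinitely many good $k$ with $N_k>1$, and consider on $|\zeta|<2$ the maps
$$\beta_k(\zeta)=f^{n_k}\psi(t+2^{-k}\zeta),\qquad v_k(\zeta)=N_k^{-1}\,Df^{n_k}v(t+2^{-k}\zeta).$$
Because the indices are good, both sequences are uniformly bounded. Pass to limits $\beta$ and $v_\infty$. The map $\beta$ is a transversal, since $u_\beta(0)=0$ and $\max_{\overline{\mathbb D}}u_\beta\ge1$. Also $\max_{\overline{\mathbb D}}\|v_\infty\|=1$. We have
$$\det(\beta_k',v_k)=2^{-k}N_k^{-1}(\operatorname{Jac}f)^{n_k}\det(\psi',v)(t+2^{-k}\zeta)\longrightarrow0,$$
so $v_\infty$ is tangent to $\beta$.

Each crossing of $\beta$ continues to a crossing of $\beta_k$. There $v_k$ is tangent to $W^s(p)$, by (7) and the invariance of $W^s(p)$. So at each crossing of $\beta$, the vector $v_\infty$ is tangent to two transverse curves, and it vanishes. By (F4) this gives $v_\infty\equiv0$, a contradiction.

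Therefore $\log N_l\le(n_l-n_k)\log\Lambda$ for some $k\in[(1-\varepsilon)l,l]$. Since $\varepsilon$ is arbitrary, (9) follows.

*(iii) Conclusion.* Let $\zeta=\chi(z)$, with $z\to e^{i\vartheta}$ in a Stolz angle. Define $l$ and $n$ by
$$2^{-l-1}<|\zeta-t|\le2^{-l},\qquad 1\le d^nu(\zeta)<d.$$
Then $n\ge n_l$, and $n-n_l=o(l)$ by (8). The form $\omega$ is bounded on the compact set $K^-\cap\{1\le G\le d\}$. Hence, at $\zeta$,
$$|\omega(v)|=d^{-n}|\omega(Df^nv)|\le C\,d^{-n}\Lambda^{n-n_l}N_l\le2^{-l+o(l)}\longrightarrow0.$$
So $\omega(v)\circ\chi$ has nontangential limit $0$ on a set of positive measure. By Privalov's uniqueness theorem, $\omega(v)\equiv0$ on $\Omega$. This again contradicts Theorem 4.2. ∎

**Proof of Theorem A.** Let $K$ be the common slice, and put $w_1=G_f\gamma_1$ and $w_2=G_g\gamma_2$. We first check that the Riesz measures of $w_1$ and $w_2$ are not mutually singular.

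Choose a disc $X\Subset\mathbb D$ that meets both $K$ and its complement. By the maximum principle, $\partial X\not\subset K$. Let $w$ be the Perron solution on $X\setminus K$ with boundary values $\min(w_1,w_2)$, extended by $0$ on $K$. Then $0\le w\le\min(w_1,w_2)$, and $w>0$ near $\partial X\setminus K$. So $w$, $w_1-w$ and $w_2-w$ are admissible on $X$. The function $w$ is not harmonic, since it has a zero and is not identically zero. Thus $0\ne\Delta w\le\Delta w_i$ for $i=1,2$.

Proposition 6.1 now applies. The maps $f^{k_j}\gamma_1T_j$ and $P^{-1}g^{l_j}\gamma_2T_j$ both converge to $\psi$. They have the same slice for $f$, because $P^{-1}(K_g^+)=K_f^+$. By Proposition 7.1 they are equal for large $j$. Hence $\gamma_2=P'\circ\gamma_1$, where $P'=g^{-l_j}Pf^{k_j}$. Since $G_g\circ P'$ is a positive multiple of $G_f$, (F7) completes the proof. ∎

## 8. Proofs of the corollaries

We use the facts that $J^+$ is the support of $dd^cG$ [BS1], and that the stable and unstable manifolds of any saddle are dense in $J^+$ and $J^-=\partial K^-$ respectively [BS2].

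**Corollary C.** Let $B\subset V$ be a ball centred at a point of $J_f^+$. For $z\in B\cap U_f^+$, the complex line through $z$ and the centre cuts $B$ in a transversal disc $\gamma$. Theorem A, applied to $\gamma$ and $\sigma\circ\gamma$, gives $\sigma(z)=P(z)$ for some $P$ conjugating iterates of $f$ and $g$. By (F7) there are only countably many such $P$. By Baire's theorem, one of the analytic sets $\{\sigma=P\}$ has nonempty interior. So $\sigma=P$ on $V$. ∎

**Corollary D.** Suppose that such a foliation exists. Take a flow box $\mathbb D\times\mathbb D$ centred on $J^+$, with plaques $\{s\}\times\mathbb D$. A plaque either lies in $J^+$ or misses it, so it lies in $K^+$ or in $U^+$. The uncountably many discs $\mathbb D\times\{\tau\}$ therefore have the same nontrivial slice. By Theorem A, they are all images of one disc under the countable group $\operatorname{Sym}(f)$. This is impossible. ∎

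**Corollary E.** Let $\sigma$ be the biholomorphism. The bounded plurisubharmonic function $G_g\circ\sigma$ is constant on $W^s(p)\simeq\mathbb C$, and hence on $J_f^+$. Call the constant $\kappa$.

Suppose that $\kappa>0$. Near a point of $J_f^+$ we can write $G_g\circ\sigma=\kappa+\operatorname{Re}F$, where $F$ is a holomorphic submersion. The closed positive current $dd^cG_f$ is then locally supported in $\{\operatorname{Re}F=0\}$. By the support theorem [De, Chapter III, §2], its support is locally a union of fibres of $F$. This contradicts Corollary D.

So $\kappa=0$. Each vertical line meets $K_f^+$ in a compact set whose boundary lies in $J_f^+$. The maximum principle gives $\sigma(K_f^+)\subset K_g^+$. The same argument applies to $\sigma^{-1}$, and Corollary C finishes the proof. ∎

**Corollary F.** Let $\Phi$ be the conjugacy. It maps $K_f^\pm$ onto $K_g^\pm$. After inverting both maps if necessary, we may assume that a saddle $p$ has a non-real unstable multiplier $\lambda$. Let $\psi$ and $\widetilde\psi$ be the linearizing parametrizations of $W^u(p)$ and $W^u(\Phi(p))$, with multipliers $\lambda$ and $\widetilde\lambda$.

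The map $L=\widetilde\psi^{-1}\Phi\psi$ is a $C^1$ diffeomorphism of $\mathbb C$ with $L(\lambda\zeta)=\widetilde\lambda L(\zeta)$. Differentiating at $0$ gives $|\widetilde\lambda|=|\lambda|$. Therefore
$$L(\zeta)=\lim_{n\to\infty}\widetilde\lambda^nL(\lambda^{-n}\zeta)=DL(0)\zeta.$$
Write $L(\zeta)=\alpha\zeta+\beta\bar\zeta$. Then $\alpha(\lambda-\widetilde\lambda)=\beta(\bar\lambda-\widetilde\lambda)=0$. Since $\lambda\notin\mathbb R$, one of $\alpha,\beta$ vanishes.

Replacing $(\Phi,g)$ by $(\bar\Phi,\bar g)$ if necessary, we may assume that $\Phi\circ\psi$ is holomorphic. Theorem A, applied to $\psi$ and $\Phi\circ\psi$, gives a polynomial automorphism $P$ equal to $\Phi$ on $W^u(p)$, and hence on $J_f^-$. This set is $f$-invariant and Zariski dense, so $Pf=gP$. ∎
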